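\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}

\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\begin{document}

\title[Degenerate optimal transport and semigeostrophic equations]{Second-order estimates for degenerate optimal transport and local well-posedness of the semigeostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipschitz estimates for optimal transport maps usually require a source density that is positive on $\R^{n}$ or on a smooth convex domain.
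We show that the optimal map from a compactly supported density $\rho$ to the uniform measure on any bounded convex domain is globally Lipschitz if $\rho^{\theta}$ is Lipschitz for some $\theta<1/(2n-2)$, and that this fails for every $\theta>1/(2n-2)$.
We deduce that the three-dimensional semigeostrophic equations in any bounded convex domain are locally well posed for compactly supported dual densities with $\rho_{0}^{\theta}$ Lipschitz, $\theta<1/4$.
The solutions may contain fronts, and they are unique among all measure-valued solutions.
\end{abstract}

\maketitle

\section{Introduction}

The second boundary value problem for the Monge-Amp\`ere equation governs the regularity of optimal transport.
Its weak solutions were constructed in the fundamental work of Brenier \cite{Brenier1991}.

Let $n\geq2$, let $\Omega\subset\R^{n}$ be a bounded convex open set with $|\Omega|=1$, and let $\Leb$ be Lebesgue measure on $\Omega$.
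For each compactly supported probability measure $\sigma$ there is a unique convex function $P[\sigma]\in C^{0,1}(\overline{\Omega})$ with mean zero such that $(\nabla P[\sigma])_{\#}\Leb=\sigma$.
Put
\[
u[\sigma](x):=\max_{y\in\overline{\Omega}}\big(x\cdot y-P[\sigma](y)\big),\quad x\in\R^{n}.
\]
When $\sigma$ has a density $\rho$, the gradient of $u=u[\rho]$ is the optimal map from $\rho$ to $\Leb$, and $u$ is a weak solution of
\begin{equation}\label{eqn1.1}
\det D^{2}u=\rho\quad\text{in}\ \R^{n},\qquad\overline{\nabla u(\R^{n})}=\overline{\Omega}.
\end{equation}

If $\rho$ is regular and bounded below on its support, and both the support and $\Omega$ are smooth and convex, then $D^{2}u$ is bounded by the results of Delano\"e \cite{Delanoe1991}, Caffarelli \cite{Caffarelli1996}, Urbas \cite{Urbas1997}, and Chen-Liu-Wang \cite{Chen2021}.
Jhaveri-Savin \cite{Jhaveri2022} studied densities that vanish like a power of the distance to the boundary of a convex domain, and Andriyanova-Chen \cite{Andriyanova2016} obtained $C^{1,\alpha}$ estimates for certain non-convex supports.
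Caffarelli's contraction theorem \cite{Caffarelli2000} and its recent extensions \cite{Bidoia2026,Gwozdz2026} concern sources that are positive on all of $\R^{n}$.

We consider the \emph{degenerate} problem, in which $\rho$ is continuous and its support has an arbitrary shape.
For other degenerate Monge-Amp\`ere problems, second-order estimates are known when $\rho^{1/(n-1)}\in C^{1,1}$; see Guan \cite{Guan1997} and Guan-Trudinger-Wang \cite{Guan1999}.
Lyu \cite{Lyu2026} proved such estimates on the sphere under the condition $\rho^{3/(2n-2)}\in C^{2,1}$, and also treated $k$-Hessian operators.
By an example of Wang \cite{Wang1995}, neither exponent can be raised.
These conditions involve at least two derivatives of $\rho$, so they are lost when $\rho$ is carried by a Lipschitz flow.
Condition (a) below involves only one.

\begin{theorem}\label{thm1.1}
Let $\rho$ be a probability density supported in $\overline{B}_{R}$. Assume one of the following:

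\emph{(a)} $\rho^{\theta}$ is $L$-Lipschitz on $\R^{n}$ for some $0<\theta<1/(2n-2)$;

\emph{(b)} $\rho^{1/(n-1)}+L|x|^{2}$ is convex on $\R^{n}$.

\noindent Then $u=u[\rho]$ has a Lipschitz gradient, and
\[
0\leq D^{2}u\leq MI\quad\text{a.e. in}\ \R^{n},
\]
where $M$ depends only on $n$, $\Omega$, $R$, $L$, and, in case \emph{(a)}, on $\theta$.
\end{theorem}

No smoothness or strict convexity of $\Omega$ is needed.
Case (b) contains the conditions mentioned above.

\begin{corollary}\label{thm1.2}
Let $\rho$ be a compactly supported probability density with $\rho^{s/(2n-2)}\in C^{s-1,1}(\R^{n})$ for some $s\in\{2,3,4\}$.
Then $\nabla u[\rho]$ is Lipschitz on $\R^{n}$.
For $n=2,3$ this covers every compactly supported $C^{3,1}$ density.
\end{corollary}

The threshold in case (a) is sharp.

\begin{theorem}\label{thm1.3}
Let $\Omega$ be a ball and $\theta>1/(2n-2)$.
There is a compactly supported probability density $\rho$ such that $\rho^{\theta}$ is Lipschitz on $\R^{n}$ and $\nabla u[\rho]$ is not Lipschitz.
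\end{theorem}

\par\vspace{2mm}
Our main purpose is the Cauchy problem for the semigeostrophic equations, the classical model for large-scale atmospheric flows and their fronts \cite{Hoskins1975,Cullen1984}.
One seeks a convex modified pressure $P_{t}(y)$ and a velocity $v_{t}(y)$ such that
\begin{equation}\label{eqn1.2}
\begin{cases}
\partial_{t}\nabla P+(v\cdot\nabla)\nabla P=J(\nabla P-y)&\text{in}\ \Omega,\\
\operatorname{div}v=0&\text{in}\ \Omega,\\
v\cdot\nu=0&\text{on}\ \partial\Omega.
\end{cases}
\end{equation}
In the physical case $n=3$ and $Jx=(-x_{2},x_{1},0)$.
We allow any antisymmetric matrix $J$ of norm at most one.
The dual density $\rho_{t}=(\nabla P_{t})_{\#}\Leb$ formally solves
\begin{equation}\label{eqn1.3}
\partial_{t}\rho+\operatorname{div}\big(\rho\,U[\rho]\big)=0,\qquad U[\rho](x):=J\big(x-\nabla u[\rho](x)\big).
\end{equation}
It has compact support exactly when $\nabla P_{t}$, which encodes the geostrophic wind and the temperature, is bounded.

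Following Loeper \cite{Loeper2006}, a \emph{weak solution} of \eqref{eqn1.3} on $[0,T]$ is a narrowly continuous curve of probability measures $\sigma_{t}$, supported in a fixed ball, such that $Q_{t}=P[\sigma_{t}]$ satisfies
\begin{equation}\label{eqn1.4}
\int\varphi\,d\sigma_{t}-\int\varphi\,d\sigma_{0}=\int_{0}^{t}\!\int_{\Omega}\nabla\varphi(\nabla Q_{s})\cdot J(\nabla Q_{s}-y)\,dy\,ds
\end{equation}
for all $\varphi\in C^{1}(\R^{n})$ and $t\in[0,T]$.
Global weak solutions were constructed by Benamou-Brenier \cite{Benamou1998} and Loeper \cite{Loeper2006}, and Lagrangian solutions of \eqref{eqn1.2} by Cullen-Feldman \cite{Cullen2006}.
These constructions use compactness and give no uniqueness.

The known results on regular solutions need a density that is bounded below.
On the torus, Loeper \cite{Loeper2006} proved local existence for positive H\"older densities, and uniqueness in that class; see also Cheng-Cullen-Feldman \cite{Cheng2018}.
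Local existence in bounded domains is treated by Silini \cite{Silini2022} for $n=2$ and in a preprint of Wilkinson \cite{Wilkinson2018} for $n=3$.
There $P_{0}$ is at least $C^{2}$ up to the boundary, which excludes both fronts and vanishing densities.
Feldman-Tudorascu \cite{Feldman2017} proved weak-strong uniqueness, given a regular solution with uniformly convex $P$.
Ambrosio-Colombo-De Philippis-Figalli \cite{Ambrosio2014} constructed global distributional solutions of \eqref{eqn1.2} in convex domains when $\rho_{0}$ is positive on all of $\R^{3}$.
They point out the obstacle for compactly supported data: the support of $\rho_{t}$ deforms, and the available second-order estimates for \eqref{eqn1.1} no longer apply.

Theorem \ref{thm1.1}(a) is insensitive to this deformation, and it gives the following result.

\begin{theorem}\label{thm1.4}
Let $\rho_{0}$ be a probability density supported in $\overline{B}_{R}$, with $\rho_{0}^{\theta}$ $L$-Lipschitz on $\R^{n}$ for some $0<\theta<1/(2n-2)$.
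Then there are $T^{*}\in(0,\infty]$ and densities $\rho_{t}$, $0\leq t<T^{*}$, such that the following hold for every $T<T^{*}$.

\emph{(i)} The curve $\rho_{t}$ is a weak solution of \eqref{eqn1.3} on $[0,T]$.
Both $\Lip(\rho_{t}^{\theta})$ and $M_{t}:=\Lip(\nabla u[\rho_{t}])$ are bounded on $[0,T]$, and $\rho_{t}=\rho_{0}\circ X_{t}^{-1}$, where $X_{t}$ is the bi-Lipschitz flow of $U[\rho_{t}]$.

\emph{(ii)} Every weak solution $\sigma_{t}$ on $[0,T]$ satisfies
\begin{equation}\label{eqn1.5}
W_{2}(\rho_{t},\sigma_{t})\leq\exp\bigg(2\int_{0}^{t}M_{s}\,ds\bigg)W_{2}(\rho_{0},\sigma_{0}).
\end{equation}
In particular, $\rho_{t}$ is the only weak solution with initial value $\rho_{0}$.

\emph{(iii)} $T^{*}$ has a positive lower bound depending only on $n,\Omega,R,L,\theta$.
If $T^{*}<\infty$, then $\int_{0}^{T^{*}}M_{t}\,dt=\infty$.
\end{theorem}

To state uniqueness in physical variables, call $(\nabla P,v)$ a \emph{renormalized solution} of \eqref{eqn1.2} on $[0,T]$ if each $P_{t}$ is convex, $\nabla P$ is bounded and measurable, $v\in L^{1}((0,T)\times\Omega)$, and
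\begin{equation}\label{eqn1.6}
\int_{\Omega}\Phi(y,\nabla P_{s})\,dy\,\Big|_{s=0}^{s=t}=\int_{0}^{t}\!\int_{\Omega}\big[v_{s}\cdot\nabla_{y}\Phi+J(\nabla P_{s}-y)\cdot\nabla_{x}\Phi\big]\,dy\,ds
\end{equation}
for all $t\in[0,T]$ and $\Phi=\Phi(y,x)\in C^{1}(\R^{2n})$.
The derivatives of $\Phi$ are evaluated at $(y,\nabla P_{s}(y))$.
The choices $\Phi=\varphi(y)x_{i}$ and $\Phi=\varphi(y)$ give the weak form of \eqref{eqn1.2}, including the boundary condition.

\begin{corollary}\label{thm1.5}
Let $\rho_{0}$ and $T<T^{*}$ be as in Theorem \ref{thm1.4}.
Then \eqref{eqn1.2} has exactly one renormalized solution on $[0,T]$ with $P_{0}=P[\rho_{0}]$.
Its pressure $P_{t}=P[\rho_{t}]$ is uniformly convex, and $v\in L^{\infty}(0,T;L^{2}(\Omega))$.
\end{corollary}

The hypothesis on $\rho_{0}$ holds for the standard mollification of every compactly supported probability measure, and it allows $\nabla P_{t}$ to be discontinuous; see Remark \ref{rem2.5}.
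To our knowledge, Theorem \ref{thm1.4} is the first well-posedness result for \eqref{eqn1.3} with continuous compactly supported densities.
It is local in time and does not cover densities that jump at the edge of their support.
We leave the endpoint $\theta=1/(2n-2)$ open.

The proof of Theorem \ref{thm1.1} follows the mechanism of Lyu \cite{Lyu2026}, which has its roots in \cite{Guan1997}.
Concavity makes the density enter only through $w=\rho^{1/(n-1)}$, a one-sided inequality for a power of $\rho$ bounds the resulting error, and the trace of the linearized operator, which is at least of order $1/w$, absorbs it.
Under condition (a) the equation cannot be differentiated twice, so we carry out these steps for a two-point function.
Our function resembles that of Andrews \cite{Andrews2012}, and we use a reflection and a concave correction of the modulus as in Ishii-Lions \cite{Ishii1990}.
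For \emph{positive} right-hand sides of low regularity, Hung-Liu-Trudinger \cite{Hung2026} obtained interior Hessian estimates by two-point and three-point maximum principles.
The passage to Theorem \ref{thm1.4} follows the outline of \cite{Loeper2006,Feldman2017}.

\par\vspace{2mm}
\textbf{Notation.}
We write $\langle x\rangle=(1+|x|^{2})^{1/2}$, and $A[\xi]=A\xi\cdot\xi$ for a symmetric matrix $A$.
The quadratic Wasserstein distance is $W_{2}$, and densities are identified with measures.
\par\vspace{2mm}

Section 2 recalls the facts we use.
Section 3 proves Theorem \ref{thm1.1}, Corollary \ref{thm1.2}, and Theorem \ref{thm1.3}.
Section 4 proves Theorem \ref{thm1.4} and Corollary \ref{thm1.5}.
Three elementary lemmas are proved in the Appendix (Section 5).

\section{Preliminaries}

We begin with standard facts on optimal transport.

\begin{lemma}[\cite{Brenier1991,Villani2003}]\label{thm2.1}
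Let $\sigma$ be a compactly supported probability measure, $P=P[\sigma]$, and $u=u[\sigma]$.

\emph{(i)} Any convex function on $\Omega$ whose gradient pushes $\Leb$ to $\sigma$ differs from $P$ by a constant.

\emph{(ii)} If $\sigma_{j}\to\sigma$ narrowly, with supports in a fixed ball, then $P[\sigma_{j}]\to P$ and $u[\sigma_{j}]\to u$ uniformly.
If $u[\sigma_{j}]$ and $u$ are $C^{1}$, their gradients converge locally uniformly.

\emph{(iii)} Suppose $u\in C^{1}$. For $y\in\Omega$, we have $x\in\partial P(y)$ if and only if $y=\nabla u(x)$.
Hence $\nabla u(\nabla P(y))=y$ a.e., and $(\nabla u)_{\#}\sigma=\Leb$.
If $\sigma$ has a density $\rho$, then $\det D^{2}u=\rho$ a.e. in $\{\rho>0\}$.

\emph{(iv)} $\nabla u$ is $M$-Lipschitz on $\R^{n}$ if and only if $P-|y|^{2}/(2M)$ is convex in $\Omega$.
\end{lemma}

The next lemma is Caffarelli's regularity theorem in its form for unbounded sources.
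We use it only qualitatively.

\begin{lemma}[\cite{Caffarelli1992,Cordero2019}]\label{thm2.2}
Let $f$ be a smooth positive probability density on $\R^{n}$.
There is a convex $u\in C^{\infty}(\R^{n})$ such that $\nabla u(\R^{n})\subset\overline{\Omega}$, $(\nabla u)_{\#}f=\Leb$, and $\det D^{2}u=f$.
\end{lemma}

We also need the superposition principle.

\begin{lemma}[{\cite[Theorem 8.2.1]{Ambrosio2008}}]\label{thm2.3}
Let $\sigma_{t}$, $0\leq t\leq T$, be a narrowly continuous curve of probability measures solving $\partial_{t}\sigma+\operatorname{div}(V\sigma)=0$, where $V$ is Borel and $\int_{0}^{T}\!\int|V_{t}|^{2}\,d\sigma_{t}\,dt<\infty$.
Then there is a random absolutely continuous curve $Z_{t}$ such that $Z_{t}$ has law $\sigma_{t}$ for every $t$ and, almost surely, $\dot{Z}_{t}=V_{t}(Z_{t})$ for a.e. $t$.
\end{lemma}

For $s=3$, and with $1/2$ replaced by any smaller number, the following inequality is \cite[Lemma 2.3]{Lyu2026}.
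For $s=4$ it is related to the Fefferman-Phong decomposition used in \cite{Guan1997}.
The Appendix gives a direct proof of both cases.

\begin{lemma}\label{thm2.4}
Let $s\in\{3,4\}$ and $L>0$. If $g>0$ on $\R$ and $g^{(s-1)}$ is $L$-Lipschitz, then
\[
g''-\frac{1}{2}\frac{(g')^{2}}{g}\geq-5L^{\frac{2}{s}}g^{1-\frac{2}{s}}.
\]
\end{lemma}

\begin{remark}\label{rem2.5}
Let $\chi$ be the standard mollifier at any scale, so that $\chi^{\theta}$ is Lipschitz.
For a compactly supported probability measure $\sigma$ and $0<\theta<1$, the function
\[
(\sigma*\chi)^{\theta}(x)=\big\|\chi^{\theta}(x-\cdot)\big\|_{L^{1/\theta}(\sigma)}
\]
is Lipschitz by Minkowski's inequality.
Thus Theorem \ref{thm1.4} applies to $\sigma*\chi$.
It also applies to $c\operatorname{dist}(x,\R^{n}\setminus D)^{m}$ for any nonempty bounded open set $D$ and $m>2n-2$.
If $\supp\rho_{0}$ is disconnected, so is $\supp\rho_{t}$, and then $P_{t}\notin C^{1}(\Omega)$.
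Such solutions carry a front throughout $[0,T^{*})$.
\end{remark}

\section{Monge-Amp\`ere equation}

Both hypotheses of Theorem \ref{thm1.1} are used only through the following inequality, which is proved in the Appendix.

\begin{lemma}\label{thm3.1}
Let $\rho$ be as in Theorem \ref{thm1.1}.
Then $w=\rho^{1/(n-1)}$ is Lipschitz, and
\begin{equation}\label{eqn3.1}
w(x+h)-w(x)-\nabla w(x)\cdot h\geq-K\big(|h|^{2}+w(x)|h|^{\varepsilon}\big)
\end{equation}
for a.e. $x$ and all $h\in\R^{n}$.
Here $K>0$ and $\varepsilon\in(0,1]$ depend only on $n$, $L$, and, in case \emph{(a)}, on $\theta$.
\end{lemma}

The main step is an a priori estimate for entire solutions.

\begin{lemma}\label{thm3.2}
Let $u\in C^{\infty}(\R^{n})$ be convex with $\det D^{2}u=w^{n-1}$, where $w>0$ satisfies \eqref{eqn3.1}.
Assume that $|\nabla u|\leq d$ and $u\geq\mu\langle x\rangle$ with $\mu>0$, and put $\Lambda=2/\mu$.
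Then
\begin{equation}\label{eqn3.2}
u(x+h)-u(x)-\nabla u(x)\cdot h\leq N\exp\big(\Lambda u(x)\big)|h|^{2}\quad\text{for all}\ x,h\in\R^{n},
\end{equation}
where $N$ depends only on $n,K,\varepsilon,d,\mu$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the auxiliary function.}
Let $\gamma=\varepsilon/2$ and $b=\Lambda d+1$, and define
\[
\psi(x):=\Lambda u(x)-\langle x\rangle,\qquad\omega(r):=\int_{0}^{r}t\big(1+\exp(-t^{\gamma})\big)\,dt.
\]
Then $\psi\geq\langle x\rangle$, $|\nabla\psi|\leq b$, and
\begin{equation}\label{eqn3.3}
\frac{r^{2}}{2}\leq\omega(r)\leq r^{2}\leq r\omega'(r).
\end{equation}
Moreover,
\[
\delta(r):=1-\frac{r\omega''(r)}{\omega'(r)}=\frac{\gamma r^{\gamma}}{1+\exp(r^{\gamma})}\in\Big[\frac{\gamma}{4}r^{\gamma},\frac{1}{4}\Big]\quad\text{for}\ 0<r\leq1.
\]
Since $\gamma<\varepsilon\leq1$, we can fix $r_{0}\in(0,1]$ such that
\begin{equation}\label{eqn3.4}
8br\leq\delta(r)\quad\text{and}\quad(n-1)Kr^{\varepsilon}+2n\Lambda dr<\frac{\delta(r)}{3}\quad\text{for}\ 0<r\leq r_{0}.
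\end{equation}
Set $N:=\max\{2,12K,4d/r_{0}\}$ and $\eta:=N\exp\psi$, and consider
\[
G(x,h):=u(x+h)-u(x)-\nabla u(x)\cdot h-\eta(x)\,\omega(|h|).
\]
It suffices to show that $G\leq0$. Suppose that $\sup G>0$. Since
\[
G(x,h)\leq2d|h|-\frac{1}{2}\eta(x)|h|^{2}\leq\frac{2d^{2}}{\eta(x)}
\]
and $\eta\geq N\exp\langle x\rangle$, the set $\{G\geq c\}$ is compact for each $c>0$.
Hence $G$ has a positive maximum at some $(x,h)$. With $r=|h|$, we have there
\begin{equation}\label{eqn3.5}
\eta\omega\leq2dr\quad\text{and}\quad0<r\leq\frac{4d}{N}\leq r_{0}.
\end{equation}
Below, $\eta$, $\psi$, $w$ and their derivatives are evaluated at $x$ unless stated otherwise, and $\omega$, $\delta$ at $r$.

\par\vspace{2mm}
\textbf{Step 2: conditions at the maximum.}
Write
\[
e=\frac{h}{r},\quad p=\nabla\psi,\quad A=D^{2}u(x),\quad\widetilde{A}=D^{2}u(x+h),\quad a=\frac{\eta\omega'}{r}.
\]
The equations $\nabla_{h}G=0$ and $\nabla_{x}G=0$ read
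\[
\nabla u(x+h)-\nabla u(x)=are,\qquad\nabla u(x+h)-\nabla u(x)-rAe=\eta\omega p.
\]
Therefore
\[
\alpha:=A[e]=a(1-\kappa),\quad\text{where}\quad\kappa:=\frac{\omega}{\omega'}\,p\cdot e.
\]
By \eqref{eqn3.3} and \eqref{eqn3.4},
\begin{equation}\label{eqn3.6}
|\kappa|\leq br\leq\frac{1}{2},\qquad\eta\omega\leq ar^{2},\qquad\alpha\geq\frac{\eta}{2}\geq1.
\end{equation}

For $\xi\in\R^{n}$ and $\tau\in\R$, the second derivative of $t\mapsto G(x+t\xi,h+t\tau e)$ at $t=0$ is nonpositive.
Since $\eta\omega''=a(1-\delta)$, this says that
\begin{equation}\label{eqn3.7}
0\geq\widetilde{A}[\xi+\tau e]-D^{3}u(x)(\xi,\xi,h)-\eta\omega\,D^{2}\psi[\xi]+E(\xi,\tau),
\end{equation}
where
\[
E(\xi,\tau):=-A[\xi]-2\tau Ae\cdot\xi-\eta\omega(p\cdot\xi)^{2}-2ar\tau\,p\cdot\xi-a(1-\delta)\tau^{2}.
\]

\par\vspace{2mm}
\textbf{Step 3: the choice of directions.}
Complete $\xi_{1}:=e/\sqrt{\alpha}$ to a basis $\xi_{1},\dots,\xi_{n}$ with $A\xi_{i}\cdot\xi_{j}=0$ for $i\neq j$ and $A[\xi_{i}]=1$.
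Then $\sum_{i}\xi_{i}\otimes\xi_{i}=A^{-1}$. Put
\[
\beta:=\frac{w(x+h)}{w(x)},\quad s:=1+\sqrt{\beta},\quad\tau_{1}:=-\frac{s}{\sqrt{\alpha}},\quad\tau_{i}:=-r\,p\cdot\xi_{i}\quad(i\geq2).
\]
For $i\geq2$ we have $Ae\cdot\xi_{i}=0$, so \eqref{eqn3.6} gives
\begin{equation}\label{eqn3.8}
E(\xi_{i},\tau_{i})=-1+\big((1+\delta)ar^{2}-\eta\omega\big)(p\cdot\xi_{i})^{2}\geq-1.
\end{equation}
For $i=1$ we use $\alpha=a(1-\kappa)$, and then $s\geq1$, \eqref{eqn3.6}, and \eqref{eqn3.4}:
\begin{align}\label{eqn3.9}
E(\xi_{1},\tau_{1})&=-1+2s+\frac{2rs\,p\cdot e-(\eta\omega/a)(p\cdot e)^{2}-(1-\delta)s^{2}}{1-\kappa}\nonumber\\
&=-(s-1)^{2}+\frac{(\delta-\kappa)s^{2}+2rs\,p\cdot e-(\eta\omega/a)(p\cdot e)^{2}}{1-\kappa}\nonumber\\
&\geq-\beta+\frac{(\delta-4br)s^{2}}{1-\kappa}\geq-\beta+\frac{\delta}{3}.
\end{align}

Let $Z$ be the matrix with columns $\xi_{i}+\tau_{i}e$.
Its first column is $-\sqrt{\beta}\,\xi_{1}$, and for $i\geq2$ its $i$-th column differs from $\xi_{i}$ by a multiple of $\xi_{1}$.
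Hence $(\det Z)^{2}=\beta/\det A$.
The equation gives $\det\widetilde{A}=\beta^{n-1}\det A$, so by the arithmetic-geometric mean inequality,
\begin{equation}\label{eqn3.10}
\sum_{i=1}^{n}\widetilde{A}[\xi_{i}+\tau_{i}e]=\tr\big(Z^{T}\widetilde{A}Z\big)\geq n\big(\det\widetilde{A}\,(\det Z)^{2}\big)^{\frac{1}{n}}=n\beta.
\end{equation}
Differentiating $\log\det D^{2}u=(n-1)\log w$ once, we get
\begin{equation}\label{eqn3.11}
\sum_{i=1}^{n}D^{3}u(x)(\xi_{i},\xi_{i},h)=(n-1)\frac{\nabla w\cdot h}{w}.
\end{equation}
Now sum \eqref{eqn3.7} over the pairs $(\xi_{i},\tau_{i})$ and insert \eqref{eqn3.8}--\eqref{eqn3.11}. The result is
\begin{equation}\label{eqn3.12}
0\geq(n-1)\frac{w(x+h)-w(x)-\nabla w(x)\cdot h}{w(x)}+\frac{\delta}{3}-\eta\omega\tr\big(A^{-1}D^{2}\psi\big).
\end{equation}

\par\vspace{2mm}
\textbf{Step 4: absorbing the degenerate term.}
Let $\lambda_{1}\geq\dots\geq\lambda_{n}$ be the eigenvalues of $A$.
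Since $\lambda_{1}\geq\alpha\geq1$,
\[
\tr A^{-1}\geq\sum_{i=2}^{n}\frac{1}{\lambda_{i}}\geq(n-1)\Big(\frac{\lambda_{1}}{\det A}\Big)^{\frac{1}{n-1}}\geq\frac{n-1}{w}.
\]
Also $D^{2}\psi\leq\Lambda A-\langle x\rangle^{-3}I$ and $\eta\geq N\exp\langle x\rangle\geq N\langle x\rangle^{3}/6$.
With \eqref{eqn3.3} and \eqref{eqn3.5}, this yields
\[
-\eta\omega\tr\big(A^{-1}D^{2}\psi\big)\geq(n-1)\frac{N}{12}\frac{r^{2}}{w}-2n\Lambda dr.
\]
As $w$ is smooth, \eqref{eqn3.1} holds at every point. Thus \eqref{eqn3.12} implies
\[
0\geq(n-1)\Big(\frac{N}{12}-K\Big)\frac{r^{2}}{w}+\frac{\delta}{3}-(n-1)Kr^{\varepsilon}-2n\Lambda dr.
\]
The right-hand side is positive by \eqref{eqn3.4} and the choice of $N$.
This contradiction proves \eqref{eqn3.2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Translating $\Omega$ adds a linear function to $u[\rho]$, so we may assume that $B_{3\mu}\subset\Omega\subset B_{d}$ for some $\mu,d>0$.
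Let $w=\rho^{1/(n-1)}$, let $\chi_{j}$ be the standard mollifier at scale $1/j$, and set
\[
w_{j}:=c_{j}\big(w*\chi_{j}+j^{-1}\exp(-|x|^{2})\big),\qquad\rho_{j}:=w_{j}^{n-1},
\]
where $c_{j}$ makes $\int\rho_{j}=1$.
By dominated convergence, $c_{j}\to1$ and $\rho_{j}\to\rho$ in $L^{1}$.
Inequality \eqref{eqn3.1} is preserved by convolution with $\chi_{j}$, and $D^{2}\exp(-|x|^{2})\geq-2I$.
Hence, for large $j$, $w_{j}$ satisfies \eqref{eqn3.1} with $2K+2$ in place of $K$.

Let $u_{j}$ be given by Lemma \ref{thm2.2} for $\rho_{j}$, normalized by $u_{j}(0)=2dR+\mu$.
Then $|\nabla u_{j}|\leq d$.
For large $j$, the mass of $\rho_{j}$ outside $\overline{B}_{R}$ is less than $|B_{\mu}|$.
So for each $x\neq0$, the ball $B_{\mu}(2\mu x/|x|)\subset\Omega$ contains $\nabla u_{j}(z)$ for some $z\in\overline{B}_{R}$, and
\[
u_{j}(x)\geq u_{j}(z)+\nabla u_{j}(z)\cdot(x-z)\geq u_{j}(0)-2dR+\mu|x|\geq\mu\langle x\rangle.
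\]
Lemma \ref{thm3.2} therefore applies with $N$ independent of $j$.
In particular, $D^{2}u_{j}$ is locally uniformly bounded, and a subsequence converges in $C^{1}_{\mathrm{loc}}$ to a convex function $\tilde{u}$ with $(\nabla\tilde{u})_{\#}\rho=\Leb$.
With $M:=2N\exp(\Lambda(3dR+\mu))$, we have
\begin{equation}\label{eqn3.13}
\tilde{u}(x+h)\leq\tilde{u}(x)+\nabla\tilde{u}(x)\cdot h+\frac{M}{2}|h|^{2}\quad\text{for}\ x\in\overline{B}_{R},\ h\in\R^{n}.
\end{equation}

The compact set $\nabla\tilde{u}(\overline{B}_{R})$ has full $\Leb$-measure, so it contains $\Omega$.
Let $\widetilde{P}$ be the Legendre transform of $\tilde{u}$, and let $y=\nabla\tilde{u}(x)$ with $x\in\overline{B}_{R}$.
Then $\widetilde{P}(y)=x\cdot y-\tilde{u}(x)$, and \eqref{eqn3.13} with $h=(y'-y)/M$ gives
\[
\widetilde{P}(y')\geq(x+h)\cdot y'-\tilde{u}(x+h)\geq\widetilde{P}(y)+x\cdot(y'-y)+\frac{|y'-y|^{2}}{2M}\quad\text{for all}\ y'.
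\]
Thus $\widetilde{P}-|y|^{2}/(2M)$ is finite and has a supporting plane at each point of $\Omega$, so it is convex there.
The same inequality shows that $\nabla\widetilde{P}(\nabla\tilde{u}(x))=x$ for $\rho$-a.e. $x$, whence $(\nabla\widetilde{P})_{\#}\Leb=\rho$.
Parts (i) and (iv) of Lemma \ref{thm2.1} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thm1.2}]
For $s=2$, condition (b) is immediate.
For $s=3,4$ and $\tau>0$, let $g$ be the restriction of $\rho^{s/(2n-2)}+\tau$ to a line.
Then $g^{(s-1)}$ is $L$-Lipschitz, with $L$ independent of $\tau$ and of the line.
Since $1-2/s\leq1/2$, Lemma \ref{thm2.4} gives
\[
\big(g^{\frac{2}{s}}\big)''=\frac{2}{s}\,g^{\frac{2}{s}-1}\bigg(g''-\Big(1-\frac{2}{s}\Big)\frac{(g')^{2}}{g}\bigg)\geq-\frac{10}{s}L^{\frac{2}{s}}.
\]
Letting $\tau\to0$, we obtain (b).
For the last assertion take $s=2n-2$.
\end{proof}

The next proof uses a cusp of the kind introduced by Wang \cite{Wang1995}.

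\begin{proof}[Proof of Theorem \ref{thm1.3}]
We may assume that $\Omega$ is centered at $0$.
Let $m=1/\theta<2n-2$, and choose $\alpha>1$ such that
\begin{equation}\label{eqn3.14}
(2n-2)(\alpha-1)-\alpha m>0.
\end{equation}
Write $x=(x',x_{n})$ and define the probability density
\[
\rho(x):=c\big(\min\{|x'|^{\alpha},1-|x'|\}-|x_{n}|\big)_{+}^{m}.
\]
Then $\rho^{\theta}$ is Lipschitz, and $S:=\supp\rho\subset\{|x_{n}|\leq|x'|^{\alpha}\leq1\}$.

Let $P=P[\rho]$ and $u=u[\rho]-u[\rho](0)$, and suppose that $\nabla u$ is $M$-Lipschitz.
By Lemma \ref{thm2.1}(i), $u$ depends only on $|x'|$ and $|x_{n}|$.
Write $u(x',0)=V(|x'|)$. Then $V$ is nonnegative and nondecreasing, and
\[
|\partial_{n}u(x)|\leq M|x_{n}|,\qquad V(|x'|)\leq u(x)\leq V(|x'|)+Mx_{n}^{2}.
\]

We claim that for some $s_{0}>0$,
\begin{equation}\label{eqn3.15}
V(s)>Ms^{2\alpha}\quad\text{for}\ 0<s\leq s_{0}.
\end{equation}
Suppose that $V(s)\leq Ms^{2\alpha}$ for some $s\in(0,1]$.
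Then $0\leq u\leq2Ms^{2\alpha}$ on $\{|x'|\leq s,\ |x_{n}|\leq s^{\alpha}\}$.
On $S_{s}:=S\cap\{|x'|\leq s/2\}$, convexity gives $|\nabla_{x'}u|\leq4Ms^{2\alpha-1}$, while $|\partial_{n}u|\leq Ms^{\alpha}$.
Hence, with constants independent of $s$,
\[
c_{1}s^{\alpha(m+1)+n-1}=\int_{S_{s}}\rho\leq|\nabla u(S_{s})|\leq C_{1}s^{\alpha+(n-1)(2\alpha-1)}.
\]
By \eqref{eqn3.14}, this bounds $s$ away from zero, and \eqref{eqn3.15} follows.

Let $t>0$ be small and $y:=\nabla u(te_{n})$.
Then $y=y_{n}e_{n}$ with $0\leq y_{n}\leq Mt$, so $y\in\Omega$ and $te_{n}\in\partial P(y)$.
Since $\nabla P\in S$ a.e., there are points $y^{k}\to y$ with $(y^{k}-y)/|y^{k}-y|\to e_{n}$ and $\nabla P(y^{k})\to z\in S$.
Then $z\in\partial P(y)$, that is, $\nabla u(z)=y$, and the monotonicity of $\partial P$ gives $z_{n}\geq t$.
By convexity and $u(0)=0$,
\[
V(|z'|)\leq u(z)\leq z\cdot y\leq Mtz_{n}.
\]
As $0<t\leq z_{n}\leq|z'|^{\alpha}$, we get $V(|z'|)\leq M|z'|^{2\alpha}$, so $|z'|>s_{0}$ by \eqref{eqn3.15}.
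Since $z_{n}\leq1$, it follows that $0<V(s_{0})\leq V(|z'|)\leq Mt$.
This is false for small $t$.
\end{proof}

\section{Semigeostrophic equations}

A Lipschitz bound for one optimal map controls its distance to every other optimal plan.
This principle goes back to Ambrosio (see \cite{Gigli2011}); for estimates of the form below, see Li-Nochetto \cite{Li2021}.
The short proof is given in the Appendix.

\begin{lemma}\label{thm4.1}
Let $\rho$ and $\sigma$ be compactly supported probability measures, and suppose that $\nabla u[\rho]$ is $M$-Lipschitz on $\R^{n}$. Then
\[
\int_{\Omega}\big|\nabla u[\rho]\big(\nabla P[\sigma](y)\big)-y\big|^{2}\,dy\leq M^{2}W_{2}(\rho,\sigma)^{2}.
\]
\end{lemma}

Put $d=\sup_{\Omega}|y|$.
Suppose that $t\mapsto\varrho_{t}$ is piecewise constant or narrowly continuous, with supports in a fixed ball, and that $M_{t}=\Lip(\nabla u[\varrho_{t}])$ is bounded.
By Lemma \ref{thm2.1}(ii), $M_{t}$ is measurable.
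Since $J$ is antisymmetric, $U[\varrho_{t}]$ is divergence free and $z\cdot Jz=0$ for all $z$.
The flow $X_{t}$ of $U[\varrho_{t}]$ therefore preserves Lebesgue measure and satisfies
\begin{equation}\label{eqn4.1}
\Lip(X_{t}),\ \Lip\big(X_{t}^{-1}\big)\leq\exp\bigg(\int_{0}^{t}M_{s}\,ds\bigg),\qquad|X_{t}(x)|\leq|x|+td.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1.4}]
\textbf{Step 1: existence.}
Let $\mathcal{A}$ be the set of probability densities $\varrho$ supported in $\overline{B}_{R+1}$ with $\Lip(\varrho^{\theta})\leq2L$.
By the Arzel\`a-Ascoli theorem, $\mathcal{A}$ is closed under narrow convergence.
By Theorem \ref{thm1.1}, there is $M$ such that $\Lip(\nabla u[\varrho])\leq M$ for all $\varrho\in\mathcal{A}$. Set
\[
T_{0}:=\min\Big\{\frac{\log2}{M},\frac{1}{d}\Big\}.
\]

For $\tau>0$ write $t_{\tau}=\tau\lfloor t/\tau\rfloor$.
On successive intervals of length $\tau$, define
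\[
\partial_{t}X_{t}^{\tau}=U\big[\rho_{t_{\tau}}^{\tau}\big](X_{t}^{\tau}),\quad X_{0}^{\tau}=\mathrm{id},\quad\rho_{t}^{\tau}:=(X_{t}^{\tau})_{\#}\rho_{0}=\rho_{0}\circ(X_{t}^{\tau})^{-1}.
\]
If $t\leq T_{0}$ and $\rho^{\tau}$ lies in $\mathcal{A}$ at all grid times before $t$, then \eqref{eqn4.1} gives $\rho_{t}^{\tau}\in\mathcal{A}$.
By induction, the scheme is defined and stays in $\mathcal{A}$ on $[0,T_{0}]$.

The maps $X^{\tau}$ are locally bounded and locally Lipschitz in $(t,x)$, uniformly in $\tau$.
Along a sequence $\tau\to0$, they converge locally uniformly to a map $X$.
Put $\rho_{t}:=(X_{t})_{\#}\rho_{0}$, a narrowly continuous curve.
For every $t$ we have $\rho_{t_{\tau}}^{\tau}\to\rho_{t}$ narrowly.
Hence $\rho_{t}\in\mathcal{A}$, and $U[\rho_{t_{\tau}}^{\tau}]\to U[\rho_{t}]$ locally uniformly by Lemma \ref{thm2.1}(ii).
By dominated convergence,
\[
X_{t}(x)=x+\int_{0}^{t}U[\rho_{s}](X_{s}(x))\,ds.
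\]
So $X_{t}$ is the flow of $U[\rho_{t}]$.
Differentiating $\int\varphi(X_{t})\,d\rho_{0}$ and using Lemma \ref{thm2.1}(iii), we obtain \eqref{eqn1.4}.
This proves (i) on $[0,T_{0}]$.

\par\vspace{2mm}
\textbf{Step 2: stability.}
Let $\rho_{t}$ satisfy (i) on $[0,T]$, and write $u_{t}=u[\rho_{t}]$.
Let $\sigma_{t}$ be any weak solution, and $Q_{t}=P[\sigma_{t}]$.
By Lemma \ref{thm2.1}(ii), $Q_{t}(y)$ is continuous in $(t,y)$, so its gradient is jointly measurable.
Choose a Borel map $b$ with values in $\overline{\Omega}$ such that $b_{t}(\nabla Q_{t}(y))$ is the conditional expectation of $y$ given $(t,\nabla Q_{t}(y))$, with respect to normalized Lebesgue measure on $[0,T]\times\Omega$.
By \eqref{eqn1.4}, $\sigma_{t}$ solves the continuity equation with velocity $J(x-b_{t}(x))$.
Jensen's inequality and Lemma \ref{thm4.1} give, for a.e. $t$,
\begin{equation}\label{eqn4.2}
\|\nabla u_{t}-b_{t}\|_{L^{2}(\sigma_{t})}\leq\|\nabla u_{t}(\nabla Q_{t})-y\|_{L^{2}(\Omega)}\leq M_{t}W_{2}(\rho_{t},\sigma_{t}).
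\end{equation}

Let $Z_{t}$ be the random curve of Lemma \ref{thm2.3}.
After enlarging the probability space, we can choose $\xi$ with law $\rho_{0}$ and $\mathbb{E}|\xi-Z_{0}|^{2}=W_{2}(\rho_{0},\sigma_{0})^{2}$.
Put $\xi_{t}=X_{t}(\xi)$ and $H(t)=\mathbb{E}|\xi_{t}-Z_{t}|^{2}$.
Then $H$ is Lipschitz and $W_{2}(\rho_{t},\sigma_{t})^{2}\leq H(t)$.
By the antisymmetry of $J$ and \eqref{eqn4.2}, for a.e. $t$,
\begin{align*}
H'(t)&=-2\,\mathbb{E}\big[(\xi_{t}-Z_{t})\cdot J\big(\nabla u_{t}(\xi_{t})-b_{t}(Z_{t})\big)\big]\\
&\leq2\sqrt{H}\,\Big(M_{t}\sqrt{H}+\|\nabla u_{t}-b_{t}\|_{L^{2}(\sigma_{t})}\Big)\leq4M_{t}H.
\end{align*}
Gronwall's inequality proves \eqref{eqn1.5}.

\par\vspace{2mm}
\textbf{Step 3: continuation.}
Let $T^{*}\geq T_{0}$ be the supremum of those $T$ for which a solution satisfying (i) exists on $[0,T]$.
By Step 2, these solutions agree on their common intervals.
Suppose that $T^{*}$ and $\int_{0}^{T^{*}}M_{t}\,dt$ are both finite.
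By \eqref{eqn4.1}, the supports of $\rho_{t}$ and the constants $\Lip(\rho_{t}^{\theta})$ are bounded on $[0,T^{*})$.
Step 1 then continues the solution from any $t<T^{*}$ for a time independent of $t$.
This contradicts the definition of $T^{*}$ and proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{thm1.5}]
Write $u_{t}=u[\rho_{t}]$, $P_{t}=P[\rho_{t}]$, and $M=\sup_{[0,T]}M_{t}$.
By Lemma \ref{thm2.1}(iv), $D^{2}P_{t}\geq M^{-1}I$.

As in \cite{Cullen2006}, consider the physical trajectories $Y_{t}:=\nabla u_{t}\circ X_{t}$.
Lemmas \ref{thm4.1} and \ref{thm2.1}(iii) give $\|\nabla u_{s}-\nabla u_{t}\|_{L^{2}(\rho_{t})}\leq MW_{2}(\rho_{s},\rho_{t})$, and therefore
\[
\|Y_{t}-Y_{s}\|_{L^{2}(\rho_{0})}\leq2M\|X_{t}-X_{s}\|_{L^{2}(\rho_{0})}\leq C|t-s|.
\]
Thus $t\mapsto Y_{t}\in L^{2}(\rho_{0})$ is differentiable a.e., with $\dot{Y}\in L^{\infty}(0,T;L^{2}(\rho_{0}))$.
The map $\Theta_{t}:=X_{t}^{-1}\circ\nabla P_{t}$ pushes $\Leb$ to $\rho_{0}$, and
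\[
Y_{t}\circ\Theta_{t}=\mathrm{id},\qquad X_{t}\circ\Theta_{t}=\nabla P_{t}\quad\text{a.e. in}\ \Omega.
\]
Define $v_{t}:=\dot{Y}_{t}\circ\Theta_{t}$, so that $v\in L^{\infty}(0,T;L^{2}(\Omega))$.
For $\Phi\in C^{1}(\R^{2n})$, the function
\[
t\mapsto\int_{\Omega}\Phi(y,\nabla P_{t})\,dy=\int\Phi(Y_{t},X_{t})\,d\rho_{0}
\]
is Lipschitz, with derivative $\int[\dot{Y}_{t}\cdot\nabla_{y}\Phi+J(X_{t}-Y_{t})\cdot\nabla_{x}\Phi]\,d\rho_{0}$ for a.e. $t$.
Changing variables by $\Theta_{t}$, we obtain \eqref{eqn1.6}.

Let $(\nabla\widetilde{P},\tilde{v})$ be another renormalized solution with the same initial value.
Taking $\Phi=\varphi(x)$ in \eqref{eqn1.6} shows that $(\nabla\widetilde{P}_{t})_{\#}\Leb$ is a weak solution of \eqref{eqn1.3}.
By Theorem \ref{thm1.4}(ii) it equals $\rho_{t}$, so $\nabla\widetilde{P}_{t}=\nabla P_{t}$.
Subtract the two identities \eqref{eqn1.6} and use a countable dense set of test functions.
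For a.e. $t$, the field $z=\tilde{v}_{t}-v_{t}\in L^{1}(\Omega)$ then satisfies
\begin{equation}\label{eqn4.3}
\int_{\Omega}z\cdot\nabla\varphi=0\quad\text{and}\quad\int_{\Omega}\partial_{i}P_{t}\,z\cdot\nabla\varphi=0\quad\text{for all}\ \varphi\in C^{1}(\R^{n}),\ 1\leq i\leq n.
\end{equation}

By Lemma \ref{thm2.1}(iii), $D^{2}u_{t}\geq M^{1-n}\rho_{t}I$ a.e.
So $u_{t}$ is locally uniformly convex on the open set $\{\rho_{t}>0\}$, and $\nabla u_{t}$ is locally bi-Lipschitz there.
Its image $\Omega_{t}\subset\Omega$ is open and has full measure.
If $y=\nabla u_{t}(x)$ with $\rho_{t}(x)>0$, then $x$ is an isolated point of the convex set $\partial P_{t}(y)$, so $\partial P_{t}(y)=\{x\}$.
Hence $\nabla P_{t}$ is locally Lipschitz in $\Omega_{t}$.

For $\varphi\in C_{c}^{1}(\Omega_{t})$, mollification allows the Lipschitz test function $\varphi\,\partial_{i}P_{t}$ in the first identity of \eqref{eqn4.3}.
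Subtracting the second identity gives $D^{2}P_{t}\,z=0$ a.e. in $\Omega_{t}$.
Since $D^{2}P_{t}\geq M^{-1}I$, we conclude that $z=0$ a.e.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{thm2.4}]
Fix $x\in\R$ and put $\ell=(g(x)/L)^{1/s}$ and $\tilde{g}(t)=g(x+\ell t)/g(x)$.
Then $\tilde{g}(0)=1$ and $\tilde{g}^{(s-1)}$ is $1$-Lipschitz.
Write $a=\tilde{g}'(0)$ and $b=\tilde{g}''(0)$.
By Taylor's formula, together with $2|t|^{3}\leq t^{2}+t^{4}$ when $s=3$, there is $c\in\R$ such that
\[
0<\tilde{g}(t)\leq q(t):=1+at+\frac{b+1}{2}t^{2}+ct^{3}+t^{4}\quad\text{for all}\ t\in\R.
\]
The roots of $q$ come in conjugate pairs, so $q=|p|^{2}$ on $\R$ for a monic complex quadratic $p$ with $|p(0)|=1$.
We have $\sqrt{q(t)}\geq\operatorname{Re}\big(\overline{p(0)}p(t)\big)$, with equality at $t=0$. Hence
\[
\frac{b+1}{2}-\frac{a^{2}}{4}=(\sqrt{q})''(0)\geq-|p''|=-2.
\]
Thus $b-a^{2}/2\geq-5$, and multiplying by $g(x)/\ell^{2}$ gives the assertion.
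\end{proof}

\begin{proof}[Proof of Lemma \ref{thm3.1}]
In case (b), $w$ is semiconvex with compact support, hence Lipschitz, and \eqref{eqn3.1} holds with $K=L$ and $\varepsilon=1$.

In case (a), write $w=\phi^{q}$ with $\phi=\rho^{\theta}$ and $q=1/((n-1)\theta)>2$.
Then $w$ is Lipschitz.
At a point $x$ where $\phi$ is differentiable, the convexity of $t\mapsto t^{q}$ gives
\begin{align*}
w(x+h)-w(x)-\nabla w(x)\cdot h&\geq q\phi(x)^{q-1}\big(\phi(x+h)-\phi(x)-\nabla\phi(x)\cdot h\big)\\
&\geq-2qL\,\phi(x)^{q-1}|h|.
\end{align*}
If $\phi(x)^{q-1}\leq|h|$, then $\phi(x)^{q-1}|h|\leq|h|^{2}$.
Otherwise $\phi(x)>|h|^{1/(q-1)}$, and
\[
\phi(x)^{q-1}|h|=\frac{w(x)|h|}{\phi(x)}\leq w(x)|h|^{\frac{q-2}{q-1}}.
\]
So \eqref{eqn3.1} holds with $K=2qL$ and $\varepsilon=(q-2)/(q-1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thm4.1}]
Write $u=u[\rho]$, $P=P[\rho]$, and $Q=P[\sigma]$.
On $\R^{n}\times\Omega$, the function $F(x,y):=u(x)+P(y)-x\cdot y$ satisfies
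\[
0\leq F(x+h,y)\leq F(x,y)+(\nabla u(x)-y)\cdot h+\frac{M}{2}|h|^{2}.
\]
First take $h=-(\nabla u(x)-y)/M$.
Then take the base point $\nabla P(y)$, where $F=0$ and $\nabla u=y$.
We obtain, for all $x$ and a.e. $y$,
\begin{equation}\label{eqn5.1}
\frac{1}{2M}|\nabla u(x)-y|^{2}\leq F(x,y)\leq\frac{M}{2}|x-\nabla P(y)|^{2}.
\end{equation}

By the gluing lemma, there are random variables $Y$ and $Z$ with laws $\Leb$ and $\sigma$ such that $\mathbb{E}|Z-\nabla P(Y)|^{2}=W_{2}(\rho,\sigma)^{2}$.
We have $x\cdot y\leq u[\sigma](x)+Q(y)$, with equality for $x=\nabla Q(y)$.
As $Z$ and $\nabla Q(Y)$ have the same law, it follows that $\mathbb{E}[Z\cdot Y]\leq\mathbb{E}[\nabla Q(Y)\cdot Y]$, and hence
\[
\mathbb{E}F(\nabla Q(Y),Y)\leq\mathbb{E}F(Z,Y).
\]
The lemma follows by applying the lower bound in \eqref{eqn5.1} to the left-hand side and the upper bound to the right-hand side.
\end{proof}

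\begin{thebibliography}{99}

\bibitem{Ambrosio2014} L. Ambrosio, M. Colombo, G. De Philippis, and A. Figalli, \emph{A global existence result for the semigeostrophic equations in three dimensional convex domains}, Discrete Contin. Dyn. Syst. \textbf{34} (2014), 1251--1268.

\bibitem{Ambrosio2008} L. Ambrosio, N. Gigli, and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Andrews2012} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem{Andriyanova2016} E. Andriyanova and S. Chen, \emph{Boundary $C^{1,\alpha}$ regularity of potential functions in optimal transportation with quadratic cost}, Anal. PDE \textbf{9} (2016), 1483--1496.

\bibitem{Benamou1998} J.-D. Benamou and Y. Brenier, \emph{Weak existence for the semigeostrophic equations formulated as a coupled Monge-Amp\`ere/transport problem}, SIAM J. Appl. Math. \textbf{58} (1998), 1450--1461.

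\bibitem{Bidoia2026} A. Bidoia, \emph{Global estimates on the Brenier map}, arXiv:2605.23731.

\bibitem{Brenier1991} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{Caffarelli1992} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. \textbf{5} (1992), 99--104.

\bibitem{Caffarelli1996} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials. II}, Ann. of Math. \textbf{144} (1996), 453--496.

\bibitem{Caffarelli2000} L. A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

\bibitem{Chen2021} S. Chen, J. Liu, and X.-J. Wang, \emph{Global regularity for the Monge-Amp\`ere equation with natural boundary condition}, Ann. of Math. \textbf{194} (2021), 745--793.

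\bibitem{Cheng2018} J. Cheng, M. Cullen, and M. Feldman, \emph{Classical solutions to semi-geostrophic system with variable Coriolis parameter}, Arch. Ration. Mech. Anal. \textbf{227} (2018), 215--272.

\bibitem{Cordero2019} D. Cordero-Erausquin and A. Figalli, \emph{Regularity of monotone transport maps between unbounded domains}, Discrete Contin. Dyn. Syst. \textbf{39} (2019), 7101--7112.

\bibitem{Cullen2006} M. Cullen and M. Feldman, \emph{Lagrangian solutions of semigeostrophic equations in physical space}, SIAM J. Math. Anal. \textbf{37} (2006), 1371--1395.

\bibitem{Cullen1984} M. Cullen and R. J. Purser, \emph{An extended Lagrangian theory of semi-geostrophic frontogenesis}, J. Atmos. Sci. \textbf{41} (1984), 1477--1497.

\bibitem{Delanoe1991} P. Delano\"e, \emph{Classical solvability in dimension two of the second boundary-value problem associated with the Monge-Amp\`ere operator}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{8} (1991), 443--457.

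\bibitem{Feldman2017} M. Feldman and A. Tudorascu, \emph{The semi-geostrophic system: weak-strong uniqueness under uniform convexity}, Calc. Var. Partial Differential Equations \textbf{56} (2017), Paper No. 158.

\bibitem{Gigli2011} N. Gigli, \emph{On H\"older continuity-in-time of the optimal transport map towards measures along a curve}, Proc. Edinb. Math. Soc. \textbf{54} (2011), 401--409.

\bibitem{Guan1997} P. Guan, \emph{$C^{2}$ a priori estimates for degenerate Monge-Amp\`ere equations}, Duke Math. J. \textbf{86} (1997), 323--346.

\bibitem{Guan1999} P. Guan, N. S. Trudinger, and X.-J. Wang, \emph{On the Dirichlet problem for degenerate Monge-Amp\`ere equations}, Acta Math. \textbf{182} (1999), 87--104.

\bibitem{Gwozdz2026} M. Gwozdz, \emph{Dimension-free Lipschitz bounds for Brenier maps to compact log-concave targets}, arXiv:2608.15906.

\bibitem{Hoskins1975} B. J. Hoskins, \emph{The geostrophic momentum approximation and the semi-geostrophic equations}, J. Atmos. Sci. \textbf{32} (1975), 233--242.

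\bibitem{Hung2026} J.-Y. Hung, J. Liu, and N. S. Trudinger, \emph{A new approach to interior estimates for fully nonlinear elliptic equations}, arXiv:2610.15457.

\bibitem{Ishii1990} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{Jhaveri2022} Y. Jhaveri and O. Savin, \emph{On the regularity of optimal transports between degenerate densities}, Arch. Ration. Mech. Anal. \textbf{245} (2022), 819--861.

\bibitem{Li2021} W. Li and R. H. Nochetto, \emph{Quantitative stability and error estimates for optimal transport plans}, IMA J. Numer. Anal. \textbf{41} (2021), 1941--1965.

\bibitem{Loeper2006} G. Loeper, \emph{A fully nonlinear version of the incompressible Euler equations: the semigeostrophic system}, SIAM J. Math. Anal. \textbf{38} (2006), 795--823.

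\bibitem{Lyu2026} Y. Lyu, \emph{Second-order estimates for degenerate complex $k$-Hessian and Christoffel-Minkowski equations}, arXiv:2603.00561.

\bibitem{Silini2022} L. Silini, \emph{Local existence of smooth solutions for the semigeostrophic equations on curved domains}, arXiv:2206.06191.

\bibitem{Urbas1997} J. Urbas, \emph{On the second boundary value problem for equations of Monge-Amp\`ere type}, J. Reine Angew. Math. \textbf{487} (1997), 115--124.

\bibitem{Villani2003} C. Villani, \emph{Topics in optimal transportation}, Graduate Studies in Mathematics, vol. 58, Amer. Math. Soc., 2003.

\bibitem{Wang1995} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge-Amp\`ere equations}, Proc. Amer. Math. Soc. \textbf{123} (1995), 841--845.

\bibitem{Wilkinson2018} M. Wilkinson, \emph{Local-in-time physical solutions of the incompressible semi-geostrophic equations in Eulerian coordinates}, arXiv:1807.01006.

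\end{thebibliography}

\end{document}
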